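\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\eps}{\epsilon}
\newcommand{\bx}{\bar{x}}

\begin{document}

\title[Conley and Hofer--Zehnder conjectures on a spectral ball]{On the
Conley and Hofer--Zehnder Conjectures for Maps of Small Spectral Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the homological Hofer--Zehnder conjecture on every closed
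monotone symplectic manifold, for all Hamiltonian diffeomorphisms in a
ball of fixed radius in the spectral metric. When the manifold has a
non-trivial finite covering, we prove the Conley conjecture on this
ball. No assumption is made on the quantum homology or on the
degeneracy of the orbits. The main new ingredient extends the
Hingston--Ginzburg theorem on symplectically degenerate maxima to
maxima which are degenerate in only some directions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

Consider a Hamiltonian diffeomorphism of a closed monotone symplectic
manifold, with spectral norm below a constant depending only on the
dimension and the monotonicity constant. We show that it has infinitely
many periodic points unless two things happen. Each of its iterates
must have the least possible number of contractible fixed points,
counted homologically, and the manifold must have no non-trivial finite
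covering.

The background is the problem, discussed by Ginzburg, G\"urel and
Macarini in the introduction to \cite{GGM}, of deciding which manifolds
satisfy the Conley conjecture. The conjecture says that all Hamiltonian
diffeomorphisms have infinitely many periodic points. It was proved for
tori by Hingston \cite{Hi} and for symplectically aspherical manifolds
by Ginzburg \cite{Gi}, following the weakly non-degenerate case in
\cite{SZ}. Later work, \cite{GG09,He,GG19}, covers the manifolds with
no spherical class on which both $\omega$ and $c_1$ are positive.
Monotone manifolds lie on the other side of this condition, and for
some of them, such as $\C P^n$, the conjecture is false.

For such manifolds one has instead the Hofer--Zehnder conjecture: more
fixed points than the homology requires should force infinitely many
periodic points. Shelukhin \cite{Sh} proved its homological form when
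the even quantum homology is semisimple; see \cite{AL,BX} for
extensions and \cite{BSWX} for recent results based on quantum Steenrod
operations. Semisimplicity is a strong restriction. It fails, for
instance, for $S^2\times X$ with $X$ symplectically aspherical.

This example also shows where the difficulty lies. Rotate $S^2$ by a
small irrational angle, and use on $X$ a function with a very flat
maximum. The top fixed point is then elliptic along $S^2$ and totally
degenerate along $X$. The proofs of the Conley conjecture, including
the contact version in \cite{GGM}, handle degenerate orbits by the
theorem on symplectically degenerate maxima (SDM), which requires
\emph{all} eigenvalues to be equal to one. Once the two factors are
coupled, the degenerate directions need not be tangent to an invariant
submanifold, so that theorem cannot be applied to them separately.
Theorem \ref{thm:sdm} below shows that such a point nevertheless forces
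infinitely many periodic points.

The results fall short of a full answer to the problem. We do not
remove the bound on the spectral norm, and we do not settle the
conjecture on magnetic flows in higher dimensions stated in
\cite{GG:wm,GGM}. We do obtain its analogue in codimension two over a
new class of bases (Corollary \ref{cor:levels}).

\section{Main results}
\label{sec:results}

\subsection{The two conjectures on a spectral ball}

Let $(M^{2n},\omega)$ be closed, connected and monotone. We scale
$\omega$ so that $[\omega]=2c_1(TM)\neq0$ on $\pi_2(M)$. Then the areas
of spheres form the group $2N\Z$, where $N$ is the minimal Chern
number. Set
$$
\eps_n=10^{-6}/n .
$$
We write $\gamma$ for the spectral norm and $\HF(x)$ for the local
Floer homology of an isolated fixed point $x$, both over $\F_2$. Recall
that $\gamma$ does not exceed the Hofer norm, and that $\dim\HF(x)=1$
when $x$ is non-degenerate.

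\begin{Theorem}
\label{thm:main}
Let $\varphi$ be a Hamiltonian diffeomorphism of $M$ with finitely many
periodic points. Assume that $\gamma(\varphi^l)<\eps_n$ for some
$l\geq1$. Then
\begin{itemize}
\item[(i)] for every $k\geq1$ we have
$\sum_x\dim\HF(x)=\dim\HH_*(M;\F_2)$, where $x$ runs over the
contractible fixed points of $\varphi^k$;
\item[(ii)] $M$ has no non-trivial connected finite covering;
\item[(iii)] $\liminf_{k\to\infty}\gamma(\varphi^k)=0$.
\end{itemize}
\end{Theorem}

Part (i) is the homological Hofer--Zehnder conjecture for these maps.
Part (ii) can be restated as follows.

\begin{Corollary}[Conley conjecture on a spectral ball]
\label{cor:conley}
Assume that $\pi_1(M)$ has a proper subgroup of finite index; for
instance, $\HH_1(M;\Z)\neq0$. Then every Hamiltonian diffeomorphism of
$M$ with spectral or Hofer norm less than $\eps_n$ has infinitely many
periodic points.
\end{Corollary}

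The degenerate case of Theorem \ref{thm:main} rests on the next result,
in which $\varphi$ need not be small. Here $\Delta$ is the mean index,
and the grading is such that a maximum of a small autonomous
Hamiltonian has degree $n$.

\begin{Theorem}[Partially degenerate maxima]
\label{thm:sdm}
Let $x$ be an isolated fixed point of a Hamiltonian diffeomorphism
$\varphi$ of $M$, with a capping $\bx$ such that
$$
\HF_n(\bx)\neq0\quad\text{and}\quad\Delta(\bx)<\eps_n .
$$
If $1$ is an eigenvalue of $D\varphi(x)$, then $\varphi$ has infinitely
many periodic points.
\end{Theorem}

\subsection{Discussion: the conditions and the method}

The case $\Delta(\bx)=0$ of Theorem \ref{thm:sdm} is the SDM theorem of
\cite{Hi,Gi,GG09}. The degeneracy hypothesis cannot be dropped, as a
small irrational rotation of $S^2$ shows.

The condition in Theorem \ref{thm:main} puts no bound on the
derivatives of $\varphi$. It holds on a Hofer neighborhood of each
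element of each compact Lie subgroup of the Hamiltonian group. The
value of $\eps_n$ is certainly not optimal. Corollary \ref{cor:conley}
applies, for example, to $Y\times X$, where $Y$ is any closed monotone
manifold and $X$ is any closed symplectically aspherical manifold with
a non-trivial finite covering.

The proof of Theorem \ref{thm:sdm} runs as follows. Near $x$ we
approximate $\varphi$ by the flow of a function $-F\leq0$, up to an
error $O(F^2)$. The function $F$ has a $\Z/p$-symmetry whose fixed
space consists of the degenerate directions. If $\varphi$ has finitely
many periodic points, then lengthening the time of this flow by four
units usually induces the zero map in narrow action windows. The
time-$T$ flow has a generating function in far fewer than $T$
variables. Smith theory then transfers the vanishing to the fixed
space, where it contradicts the existence of the class found by
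Hingston and Ginzburg.

The passage to Theorem \ref{thm:main} uses three ideas from earlier
work: the doubling of bar lengths from \cite{Sh}, interleavings defined
by products from \cite{KS}, and products of iterates of an elliptic
point as in \cite{CGG20}.

\subsection{Application: low energy levels}

\begin{Corollary}
\label{cor:levels}
Let $M$ be as in Corollary \ref{cor:conley}, and let $E$ be a function
on $M\times\C$ with a Morse--Bott minimum along $M\times\{0\}$. Then
every level of $E$ sufficiently close to $M\times\{0\}$ carries
infinitely many closed characteristics.
\end{Corollary}

Indeed, such a level has the form $|z|^2/2=h_{\arg z}(x)$ with $h$
uniformly small. Its return map is generated by $\pm h$, so it has
small Hofer norm. This is the reduction used in \cite{GG:wm} for
magnetic flows on the two-torus.

\section{Preliminaries: Floer homology}
\label{sec:prelim}

This section collects the known results we use. Conventions are those
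of \cite{GG09}. The coefficients are in a field, which is $\F_2$ unless
stated otherwise.

\subsection{Generalities: filtration and products}
\label{sec:gen}

For a capped one-periodic orbit $\bx=(x,u)$ of $H$, the action is
$\CA(\bx)=\int H_t(x(t))\,dt-\int_u\omega$. Recapping changes the
action, the degree and the mean index by one and the same element of
$2N\Z$. The action spectrum $\CS(H)$ is closed and has measure zero.

For an interval $I$ with end-points outside $\CS(H)$ we have the group
$\HF^I(H)$. To define it, it suffices to make non-degenerate the orbits
with action in $I$. End-points are always taken outside the relevant
spectra, and $c+$ denotes a number slightly larger than $c$. For
$H\geq H'$ there is a canonical continuation map
$\HF^I(H)\to\HF^I(H')$.

The pair-of-pants product
\begin{equation}
\label{eq:product}
\HF^{(a,b)}(H)\otimes\HF^{(a',b')}(H')\to
\HF^{(\max(a+b',\,a'+b),\;b+b')}(H\natural H')
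\end{equation}
has degree $-n$, is associative, and commutes with continuation in each
argument. Here $H\natural H'$ generates the composition of the flows;
it equals $H+H'$ for commuting autonomous Hamiltonians. For $H'\leq0$,
let $e(H')\in\HF_n^{(-\eta,0+)}(H')$ be the image of the fundamental
class $[M]$ under continuation from $0$. Multiplication by $e(H')$ is
the continuation map on windows of length at most $\eta$.

Put $H^{(k)}_t=kH_{kt}$ for $k\in\Z$, and let $c(a,H)$ be the spectral
invariant of a quantum homology class $a$. We set
$$
c_\pm=c([M],H^{(\pm1)}),\qquad\gamma(H)=c_++c_-,
$$
and fix classes $e_\pm\in\HF_n^{<c_\pm+}(H^{(\pm1)})$ representing
$[M]$. The norm $\gamma(\varphi)$ is the infimum of $\gamma(H)$ over
all $H$ generating $\varphi$. By monotonicity,
\begin{equation}
\label{eq:unit}
\HF_n^{<b}(0)=\{0,[M]\}\quad\text{for }0<b<2N .
\end{equation}

\subsection{Local Floer homology}
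\label{sec:local}

We refer to \cite{Gi,GG10,Ci} for the following facts. When the fixed
points are isolated, the homology of a narrow window about $c$ is the
sum of the groups $\HF(\bx)$ with $\CA(\bx)=c$. We call the image of a
class in this sum its \emph{leading term}. Some $\bx$ with
$\CA(\bx)=c_+$ has $\HF_n(\bx)\neq0$.

The group $\HF(\bx)$ lies in degrees within $n$ of $\Delta(\bx)$, and
it is invariant under deformations in which $x$ is uniformly isolated.
If all iterates of $x$ are isolated, then $\dim\HF(x^k)$ is bounded,
and equals $\dim\HF(x)$ for all large primes $k$. If $H$ is $C^2$-small
near a constant orbit $x$, then $\HF_*(x)$ is the local Morse homology
of a generating function in degree $*+n$. Thus $\HF_n(x)\neq0$ means
that this function has a local maximum.

On leading terms, \eqref{eq:product} is the local product at common
fixed points. By the \emph{rotation with angles} $\theta_j$ we mean the
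time-one map of $-\sum\theta_j|z_j|^2/2$. Suppose that the
linearizations of two germs are rotations, in the same coordinates,
with angles in $(0,\pi)$. Then
\begin{equation}
\label{eq:localproduct}
\text{the product of the two local generators is the local generator.}
\end{equation}
Indeed, the two germs and their composition deform through
non-degenerate germs to small rotations. For these, the product is the
intersection product of maxima in Morse homology.

\begin{Lemma}
\label{lemma:linear}
If $\HF_n(\bx)\neq0$ and $\Delta(\bx)<1$, then $D\varphi(x)$ is the
direct sum of a unipotent map and a rotation with angles $\theta_j>0$,
where $\sum\theta_j=\pi\Delta(\bx)$.
\end{Lemma}

\begin{proof}
The linearized flow is a limit of non-degenerate paths of index $n$.
For such a path, $n-\Delta=\sum(1-\theta/\pi)$. The sum is over the
unit eigenvalues $e^{i\theta}$ of the first kind, with
$\theta\in(0,2\pi)$; see \cite{SZ}. Since $\Delta<1$, there are $n$
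such eigenvalues and $\sum\theta=\pi\Delta$. In the limit the angles
lie in $[0,\pi)$. Hence the eigenvalues other than $1$ are
Krein-definite, and therefore semisimple.
\end{proof}

\subsection{Barcodes and the Smith inequality}

Assume that the fixed points are isolated. In each degree the groups
$\HF^{<b}(H)$ have a finite barcode. We count bars up to recapping,
that is, in degrees $0,\dots,2N-1$. The end-points of the bars account
for the local homology, so
\begin{equation}
\label{eq:count}
\sum_x\dim\HF(x)=\dim\HH_*(M)+2\cdot\#\{\text{finite bars}\}.
\end{equation}
If no finite bar has length at most $c-a$, then for $a<b<c$ the
sequence
\begin{equation}
\label{eq:short}
0\to\HF^{(a,b)}(H)\to\HF^{(a,c)}(H)\to\HF^{(b,c)}(H)\to0
\end{equation}
is exact.

We use the Smith inequality in the form
\begin{equation}
\label{eq:smith0}
\dim\HF^{I}(H)+\dim\HF^{I+N}(H)\leq\dim\HF^{2I}(H^{(2)})
\end{equation}
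for bounded $I$. It comes from Seidel's equivariant pair-of-pants
product; see \cite{Se,ShZ} and, for monotone manifolds,
\cite{Sh,CGG22}. For non-degenerate data, this product is a filtered
quasi-isomorphism from the $\Z/2$-Tate complex of
$\CF(H)\otimes_{\F_2[q^{\pm1}]}\CF(H)$ to a complex
$\big(\CF(H^{(2)})((h)),\,\partial+h\partial_1+\cdots\big)$. Here $q$
is the recapping. In the window $2I$, the elements $\bx\otimes\bx$ and
$q\,\bx\otimes\bx$ give the two terms on the left of
\eqref{eq:smith0}, while the rank of the target is at most the right
side. Both sides of \eqref{eq:smith0} are stable under perturbation, so
it holds in the degenerate case too.

Let $\beta_i(H)$ be the lengths of the finite bars. The integral of
$\dim\HF^{(a,a+\ell)}(H)$ over $a\in[0,2N]$ equals
$\ell\dim\HH_*(M)+2\sum\min(\beta_i(H),\ell)$. Integrating
\eqref{eq:smith0} with $I=(a,a+\ell)$ over $a\in[0,N]$, we obtain a
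truncated form of Shelukhin's inequality:
\begin{equation}
\label{eq:smith}
2\sum_i\min\big(\beta_i(H),\ell\big)\leq
\sum_i\min\big(\beta_i(H^{(2)}),2\ell\big).
\end{equation}

\subsection{Generating functions}
\label{sec:gf}

A symplectic map $\psi$ of $\C^n$ with $D\psi$ close to the identity
has a generating function $S$, defined by $\psi(z)-z=X_S(w)$ with
$w=(z+\psi(z))/2$. If $\psi$ is the time-one map of $G$, we normalize
$S(w)$ to be the action of the trajectory from $z$ to $\psi(z)$, closed
up by the chord, and write $S=\CG(G)$. The variation of $\CG(G)(w)$ is
the integral of the variation of $G$ along this trajectory. In
particular, $\CG$ is monotone.

Let $G$ be autonomous and equal to a negative constant outside a
compact set. For odd $m\geq10\|D^2G\|$, set
$$
\Psi_G(v_1,\dots,v_m)=Q(v)+\sum_{j\in\Z/m}
\CG(G/m)\Big(\frac{v_j+v_{j+1}}2\Big),
$$
where $Q$ is the signed area of the polygon $v$; see \cite{Th}. This
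function on $\R^{2nm}$ generates the time-one map of $G$. It is
monotone in $G$ and invariant under the unitary symmetries of $G$. For
$0<a<b$ we have
\begin{equation}
\label{eq:gf}
\HF_*^{(a,b)}(G)\cong\HH_{*+s}\big(\{\Psi_G<b\},\{\Psi_G<a\}\big),
\end{equation}
with $s$ depending only on $n$ and $m$, and continuation maps
correspond to inclusions; see \cite{Vi,MO}.

\section{Proof of Theorem \ref{thm:sdm}: partially degenerate maxima}
\label{sec:sdm}

Put $\Lambda=10^{-5}/n$. Let $2\nu\geq2$ be the algebraic multiplicity
of the eigenvalue $1$ of $D\varphi(x)$.

\subsection{A symmetric normal form}

The generating function of $\varphi$ may be flat in the degenerate
directions, so a Birkhoff normal form is not accurate enough. We expand
instead in powers of the Jacobian ideal.

\begin{Lemma}
\label{lemma:nf}
There are a Hamiltonian $H$ generating $\varphi$, Darboux coordinates
$(u,v)\in\C^{n-\nu}\times\C^\nu$ centered at $x$, and a function $F$
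such that, near $0$:
\begin{itemize}
\item[(a)] $|H_t+F|\leq CF^2$ for some constant $C$;
\item[(b)] $F(0)=0$, both $F>0$ and $dF\neq0$ away from $0$, and
$\|D^2F\|\leq\Lambda$;
\item[(c)] $F$ is invariant under a unitary action of $\Z/p$, for some
prime $p$, with fixed space $\{u=0\}$;
\item[(d)] the Hamiltonian vector field of $F(0,\cdot)$ has nilpotent
linearization at $0$.
\end{itemize}
\end{Lemma}

We will repeatedly use that, near a zero of a function $F\geq0$ with
$\|D^2F\|\leq\Lambda$,
\begin{equation}
\label{eq:grad}
|\nabla F|^2\leq2\Lambda F .
\end{equation}
This follows from $F(z-\nabla F(z)/\Lambda)\geq0$.

\begin{proof}
A unipotent symplectic map is conjugate to maps arbitrarily close to
the identity. By Lemma \ref{lemma:linear}, we can thus choose
coordinates in which $D\varphi(0)$ is a rotation in $u$ with angles
$\theta_j\in(0,\pi\eps_n)$, and is unipotent and very close to the
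identity in $v$.

By composing with Hamiltonian loops, we can make $\bx$ constant and
trivially capped. We can also prescribe the germ of $H$ at $x$ to be
any germ generating $\varphi$ with the same mean index; see \cite{Gi}
and \cite[Section 5.1]{GG09}. So the lemma concerns only germs. By
Section \ref{sec:local}, the generating function $S$ of $\varphi$ has
an isolated critical point at $0$, which is a maximum. We take
$S(0)=0$. Let $J$ be the ideal of smooth germs generated by the first
derivatives of $S$.

\emph{Step 1: an autonomous Hamiltonian modulo $J^3$.}
Let $G$ be a germ with a critical point at $0$, small Hessian, and
Jacobian ideal $J_G$. Write
$$
G(w+\zeta)=G(w)+\langle\xi,\zeta\rangle+R(w,\zeta),\qquad
R=O(|\zeta|^2),
$$
and treat $\xi=\nabla G(w)$ as an independent parameter. Then
$\CG(G)(w)-G(w)$ is a smooth function of $(w,\xi)$ of order
$O(|\xi|^2)$. Its quadratic term in $\xi$ depends only on $D^2G(w)$.
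Taylor's formula gives
\begin{equation}
\label{eq:G}
\CG(G)\equiv G+B(D^2G)[\nabla G,\nabla G]\mod J_G^3,
\end{equation}
with a universal smooth $B$, $B(0)=0$. For polynomials of degree two
this is an equality. On such polynomials with small Hessian, $\CG$ is
invertible, and $\CG^{-1}(q)=q+B'(D^2q)[\nabla q,\nabla q]$ with
$B'(0)=0$. Define
$$
G_1=S+B'(D^2S)[\nabla S,\nabla S].
$$
Then $J_{G_1}=J$. Let $q_w$ be the second Taylor polynomial of $S$ at
$w$. At the point $w$, the functions $G_1$ and $\CG^{-1}(q_w)$ have the
same value. Their gradients there differ by an element of $J^2$, and
their Hessians by an element of $J$. Hence \eqref{eq:G} gives
$\CG(G_1)\equiv S\bmod J^3$.

\emph{Step 2: an autonomous Hamiltonian modulo $J^4$.}
Let $E=P(z;\nabla G_1(z))$, where $P$ is a cubic form in the second
argument. Let $z(t)$ be the trajectory of $G_1$ whose chord has
mid-point $w$. Adding a multiple of $E$ to $G_1$ changes this
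trajectory by an element of $J^2$. So the variation formula gives
$$
\CG(G_1+E)-\CG(G_1)\equiv\int_0^1E(z(t))\,dt\equiv
\int_0^1P\big(w;A_t(w)\nabla G_1(w)\big)\,dt\mod J^4,
$$
where the matrices $A_t(w)$ are close to the identity. The operator
$P\mapsto\int P\circ A_t\,dt$ on cubic forms is invertible. We can
therefore choose $E$ so that $G=G_1+E$ satisfies
$\CG(G)\equiv S\bmod J^4$.

Interpolating linearly between these two generating functions, we write
$\varphi$ as the time-one map of $G$ composed with an isotopy whose
Hamiltonian lies in $J^4$. Thus $\varphi$ is generated by a Hamiltonian
in $G+J^4$. Put $F_1=-G$. By \eqref{eq:grad} applied to $-S$, we have
$F_1\geq-S/2\geq0$ near $0$. The Jacobian ideal of $F_1$ is $J$, and
elements of $J^4$ are $O(F_1^2)$.

\emph{Step 3: symmetry modulo $J^3$.}
Let $X=X_{F_1}$. Let $\Pi(z)$ be the spectral projection of $DX(z)$ for
the eigenvalues close to $\pm i\theta_j$. The equation $\Pi X=0$
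defines a submanifold $Z$ tangent to $\{u=0\}$ at $0$, and hence
symplectic. Along $Z$,
$$
D(\Pi X)\,X=(D\Pi\cdot X)X+DX\,\Pi X=(D\Pi\cdot X)X\in J^2 .
$$
Change Darboux coordinates, by a map tangent to the identity, so that
$Z=\{u=0\}$. The last formula says that $\partial_uF_1|_Z$ lies in the
restriction of $J^2$. Put $h(v)=F_1(0,v)$. By Nakayama's lemma, $J$ is
generated by $u$ and $\nabla h$. Therefore
$$
F_1\equiv h(v)+Q_v(u)\mod J^3,
$$
where $Q_v$ is a quadratic form and $Q_0=\sum\theta_j|u_j|^2/2$.

Choose positive integers $m_j$ such that $\sum l_jm_j=0$ for each
integer vector $l$ with $\sum l_j\theta_j=0$. This is possible because
these relations cut out a rational subspace containing the positive
vector $\theta$. Let the circle act by $u_j\mapsto e^{im_jt}u_j$. The
operator $\{Q_0,\cdot\}$ is then invertible on the span of the
non-invariant monomials in $u,\bar u$ of any given degree.

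By the implicit function theorem, there are quadratic forms $q_v(u)$,
with $q_0=0$, whose time-one maps $L_v$ make $Q_v\circ L_v$ invariant.
The time-one map of $q_v(u)$, viewed as a function of both variables,
has the form
$$
(u,v)\mapsto\big(L_vu+O(u^3),\,v+O(u^2)\big).
$$
It changes $h$ by an element of $J^3$. So we may assume that $Q_v$ is
invariant.

\emph{Step 4: symmetry modulo $J^4$.}
Modulo $J^4$, every element of $J^3$ has the form
$\chi=P(v;u,\nabla h(v))$, with $P(v;u,\xi)$ cubic in $(u,\xi)$.
Composing $F_1$ with the time-one map of $\chi$ adds
$\pm(\mathcal L_vP)(v;u,\nabla h)$ modulo $J^4$. Here $\mathcal L_v$ is
differentiation along the linear vector field
$$
\dot u=X_{Q_v}(u),\qquad\dot\xi=D^2h(v)\,i\xi .
$$
It commutes with the circle action. At $v=0$ it is the sum of
$\pm\{Q_0,\cdot\}$ and a commuting nilpotent operator. Thus, for small
$v$, it is invertible on the non-invariant part of the cubic forms.

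After one more change of coordinates, we obtain
$F_1\equiv F\bmod J^4$ with $F$ circle-invariant. Then
$F=F_1(1+O(F_1))$, and the Jacobian ideal of $F$ is $J$. This gives
(a), (b) and (d). For (c), restrict the action to $\Z/p$, where $p$ is
a prime larger than all $m_j$.
\end{proof}

\subsection{The model and the vanishing of continuation maps}
\label{sec:model}

For the rest of Section \ref{sec:sdm} the coefficients are in $\F_p$.
Fix a closed Darboux ball on which Lemma \ref{lemma:nf} and
\eqref{eq:grad} hold. For small $\delta>0$, choose
$r\geq\delta^{1/4}$ such that $\{F\leq3\delta\}\subset B(r)$ and
$r\to0$ as $\delta\to0$. Put
$$
K=\lceil\pi r^2/\delta\rceil,\qquad\eta=\delta/8 .
$$
Then $K\to\infty$ and $K\delta\to0$ as $\delta\to0$.

Let $g$ be a smooth concave function with $g(s)=s$ for $s\leq\delta$,
$g(s)=2\delta$ for $s\geq3\delta$, and $|g''|\leq1/\delta$. Set
$$
f=g(F),\qquad\kappa=g(12F)/12,
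$$
extended by constants to $M$, or to $\C^n$. By \eqref{eq:grad},
$\|D^2f\|\leq7\Lambda$. Moreover, $\kappa\leq f$ everywhere,
$\kappa\geq F/6$ on $\{F\leq\delta\}$, and $\kappa=\delta/6$ outside
$\{F<\delta/4\}$. Our model Hamiltonians are $-Tf$ with $T\leq400K$.

\begin{Lemma}
\label{lemma:vanish}
Let $\delta$ be small, $2<k\leq400K-2$, and let
$I\subset(0,2\pi r^2)$ have length at most $\eta$. If
$\HF^I(H^{(k)})=0$, then the continuation map
$$
\HF^I\big(-(k-2)f\big)\to\HF^I\big(-(k+2)f\big)
$$
is zero, both on $M$ and on $\C^n$.
\end{Lemma}

\begin{proof}
On $\{F\leq\delta\}$ we have $|H^{(k)}+kf|\leq Ck\delta F\leq\kappa$,
because $K\delta$ is small. Let $b\geq0$ be a function of $F$ which
vanishes on $\{F\leq\delta/2\}$ and is a sufficiently large constant
outside $\{F<\delta\}$. Then on all of $M$
\begin{equation}
\label{eq:sandwich}
-kf+\kappa+b\;\geq\;H^{(k)}\;\geq\;-kf-\kappa-b .
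\end{equation}

We claim that the continuation map
$$
\HF^{(-\eta,0+)}(-\kappa+b)\to\HF^{(-\eta,0+)}(-\kappa)
$$
is onto. On the shell $\{\delta/4\leq F\leq\delta/2\}$ both
Hamiltonians equal $-\delta/6$. The constant orbits there have actions
outside the window, so we leave the shell unperturbed and use the
standard complex structure on it. By \eqref{eq:grad}, its two boundary
hypersurfaces are at distance at least $\frac14\sqrt{\delta/\Lambda}$.
By the monotonicity inequality for holomorphic curves, a cylinder
crossing the shell has energy at least
$\pi\delta/(64\Lambda)>2\eta$.

Hence no Floer or continuation cylinder counted in the window crosses
the shell. The orbits inside the shell span a direct summand of each
complex, and continuation is the identity on it. The target has no
other generators, which proves the claim. Choose
$\xi\in\HF_n^{(-\eta,0+)}(-\kappa+b)$ mapping to $e(-\kappa)$.

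Consider the commuting Hamiltonians
$$
G_1=-kf+2\kappa,\qquad G_2=-kf-\kappa-b,\qquad G_3=-kf-2\kappa,
$$
and let $a\in\HF^I(G_1)$. The class $\xi$ continues to $e(G_2-G_1)$,
since $-\kappa\geq G_2-G_1$. So the continuation $a_2\in\HF^I(G_2)$ of
$a$ is also the continuation of
$$
a\cdot\xi\in\HF^I(-kf+\kappa+b).
$$
By \eqref{eq:sandwich}, the latter map factors through
$\HF^I(H^{(k)})=0$. Thus $a_2=0$.

Now multiply by $\xi$ once more. The class $a_2\cdot\xi=0$ lies in
$\HF^I(G_3)$. By naturality in the first argument, it is the
continuation of $a\cdot\xi$ to $G_3$. By naturality in the second
argument, this continuation equals $a\cdot e(-4\kappa)$, which is the
continuation of $a$ to $G_3$. So the map $\HF^I(G_1)\to\HF^I(G_3)$ is
zero. As $-(k-2)f\geq G_1$ and $G_3\geq-(k+2)f$, the lemma follows on
$M$.

Finally, the models are constant outside $B(r)$. For small $r$,
cylinders of energy less than $2\pi r^2$ with ends in $B(r)$ cannot
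leave the fixed Darboux ball. Hence $\HF^I(-Tf)$ computed on $\C^n$ is
a direct summand of the same group on $M$, compatibly with
continuation.
\end{proof}

\subsection{The fixed space}

Let $f_0$ be the restriction of $f$ to $\{u=0\}=\C^\nu$. The following
is the autonomous case of the SDM argument from \cite{Gi}.

\begin{Lemma}
\label{lemma:axis}
For all sufficiently small $a>0$ and for $a'>\frac32\pi r^2$, the map
$\HF^{(a,a')}(-Kf_0)\to\HF^{(a,a')}(-400Kf_0)$ is non-zero.
\end{Lemma}

\begin{proof}
Let $H^+\geq-Kf_0$ be a standard radial bump, equal to $0$ on $B(r)$
and to $-2K\delta\leq-2\pi r^2$ outside $B(1.1r)$. Take $\tau>0$ so
small that $\tau H^+/K$ and $-\tau f_0$ are $C^2$-small. For small $a$,
the maximum of $\tau H^+/K$ defines a class in $\HF_\nu^{(-a,a)}$. We
denote it, and its continuations, by $e$.

By Morse theory, $e$ is the class of the maximum $0$ for $-\tau f_0$.
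The orbit $0$ of $-Tf_0$ is uniformly isolated for $T\in[\tau,400K]$.
Indeed, it is an isolated critical point. By Lemma \ref{lemma:nf}(d),
in suitable linear coordinates the vector field has an arbitrarily
small Lipschitz constant near $0$. This excludes nearby non-constant
orbits of period at most $400K$; see \cite{Yo}. So, for small $a$, the
local homology of $0$ is a summand of $\HF^{(-a,a)}(-Tf_0)$ on which
continuation is an isomorphism. Thus $e\neq0$ for $-400Kf_0$.

On the other hand, $e$ vanishes in $\HF^{(-a,a')}(H^+)$. It is killed
by the first family of non-constant orbits next to the plateau, whose
action is close to $\pi r^2$. This is the computation of the symplectic
homology of a ball, \cite{FHW,Gi}. So $e$ is the image of a class
$\beta\in\HF^{(a,a')}_{\nu+1}(H^+)$ under the connecting map. The
continuation of $\beta$ to $-400Kf_0$ is therefore non-zero, and it
factors through $-Kf_0$.
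\end{proof}

The next lemma transfers vanishing to the fixed space. It combines
Borel localization with the familiar nilpotence argument for maps that
vanish on the layers of a filtration.

\begin{Lemma}
\label{lemma:ghost}
Let $\Gamma=\Z/p$ act linearly on $\R^D$. Let $X_i^j$, for
$0\leq i\leq Q$ and $0\leq j\leq L$, be open invariant sets increasing
in both indices. Assume that $Q>D+L$ and that all inclusions
$$
(X_i^{j+1},X_i^j)\to(X_{i+1}^{j+1},X_{i+1}^j)
$$
are zero in $\F_p$-homology. Then the inclusion of fixed pairs
$(X_0^L,X_0^0)^\Gamma\to(X_Q^L,X_Q^0)^\Gamma$ is zero in
$\F_p$-homology.
\end{Lemma}

\begin{proof}
We work with cohomology. Using the periodic resolution for $\Gamma$,
compute $\HH_\Gamma^*(X_i^L,X_i^0)$ from the complex
$\bigoplus_{s\geq0}C^{*-s}(X_i^L,X_i^0)$. Let $\mathfrak F^l$ be the
subcomplex whose $s$th summand is $C^{*-s}(X_i^L,X_i^{l-s})$. Here an
upper index is replaced by $0$ if it is negative, and by $L$ if it
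exceeds $L$. As a complex,
$$
\mathfrak F^l/\mathfrak F^{l+1}=
\bigoplus_{s+j=l}C^{*-s}(X_i^{j+1},X_i^j).
$$
Restriction from $i+1$ to $i$ vanishes on the cohomology of this
quotient. It therefore sends a class represented in $\mathfrak F^l$ to
a class represented in $\mathfrak F^{l+1}$. In degree $D+1$ we have
$\mathfrak F^l=0$ for $l>D+L$. Hence restriction from $Q$ to $0$ is
zero on $\HH_\Gamma^{D+1}$.

In degrees above $D$, equivariant cohomology is isomorphic to that of
the fixed pair, \cite{Br}. In degree $D+1$, the latter is the sum of
all ordinary cohomology groups of the fixed pair.
\end{proof}

\subsection{End of the proof}

Suppose that $\varphi$ has finitely many periodic points. Then there
are finitely many numbers $\alpha_i$ such that
\begin{equation}
\label{eq:spectrum}
\CS(H^{(k)})\subset\bigcup_i\,(k\alpha_i+2N\Z)\quad\text{for all }k\neq0.
\end{equation}
Call $k$ \emph{good} if $\CS(H^{(k)})$ misses $(0,2\pi r^2]$. If
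$\alpha_i$ is rational, the $i$th set in \eqref{eq:spectrum} misses
this interval for all $k$, once $r$ is small. Otherwise, the numbers
$k\alpha_i$ with $k\in4\Z$ are equidistributed modulo $2N$. Since
$r\to0$ and $K\to\infty$, for small $\delta$ there are good integers
$$
k_1<\dots<k_Q\quad\text{in }4\Z\cap[K+2,\,400K-2],\qquad Q=20K .
$$
Put $T_0=K$ and $T_i=k_i+2$. Then $T_{i-1}\leq k_i-2$.

Choose levels $0<a_0<\dots<a_L<2\pi r^2$ with gaps at most $\eta$, with
$L\leq17K$, and such that Lemma \ref{lemma:axis} applies to
$(a_0,a_L)$. Since $\|D^2(Tf)\|\leq2800\Lambda K$, we can use the same
odd $m\leq28000\Lambda K+2$ in Section \ref{sec:gf} for all the models.
The number of variables is then
$$
D=2nm\leq0.56K+4n\leq K .
$$

Set $X_i^j=\{\Psi_{-T_if}<a_j\}\subset\R^D$. These sets are
$\Z/p$-invariant. By Lemma \ref{lemma:vanish} and \eqref{eq:gf}, they
satisfy the hypotheses of Lemma \ref{lemma:ghost}. The restriction of
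$\Psi_{-Tf}$ to the fixed space is $\Psi_{-Tf_0}$. We conclude that
$$
\HF^{(a_0,a_L)}(-Kf_0)\to\HF^{(a_0,a_L)}(-T_Qf_0)
$$
is zero. As $T_Q\leq400K$, this contradicts Lemma \ref{lemma:axis}.
\qed

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

In this section the coefficients are in $\F_2$, and $H$ generates a map
with finitely many periodic points.

\subsection{Short bars}

For a capped $k$-periodic orbit $\bar y$, the \emph{slope}
$s=(\CA(\bar y)-\Delta(\bar y))/k$ is unchanged by recapping and by
iteration. So there are only finitely many slopes. If
$\HF_d(\bar y)\neq0$, then
\begin{equation}
\label{eq:slope}
|\CA(\bar y)-ks-d|\leq n .
\end{equation}

\begin{Lemma}
\label{lemma:bars}
{\rm(a)} For every $L$, the Hamiltonian $H^{(k)}$ has no finite bar of
length at most $L$ when $|k|$ is large.

{\rm(b)} If $\bx$ is a capped one-periodic orbit with $\HF(\bx)\neq0$,
then $\CA(\bx)-\Delta(\bx)\geq-c_-$.
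\end{Lemma}

\begin{proof}
By \eqref{eq:slope}, a finite bar of $H^{(k)}$ is of one of two kinds.
If its ends have the same slope, it is \emph{short}, of length at most
$2n+1$. Otherwise it is \emph{long}, of length at least
$\sigma|k|-2n-1$, where $\sigma>0$ is the least gap between slopes.

Multiplication by $e_\pm$ interleaves the filtered homology of
$H^{(k)}$ and $H^{(k+1)}$. So the bars longer than $\gamma(H)$ are
matched in each degree, and their end-points move by amounts in
$[-c_-,c_+]$; see \cite{KS}. Hence the number of long bars is constant
for $k\gg0$, and also for $k\ll0$.

Let $\beta(k)$ be the total length of the short bars. Taking
$\ell=2n+2$ in \eqref{eq:smith}, we get $\beta(2k)\geq2\beta(k)$ for
large $|k|$. But $\beta(k)$ is bounded, because the number of bars is
bounded by \eqref{eq:count}. Thus $\beta(k)=0$ for large $|k|$, which
proves (a).

For (b), let $s$ be the slope of $x$. For a large prime $k$, the orbit
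$x^k$ gives an end-point of a long or infinite bar. Follow this
end-point through the matchings from $k$ to $k+j$. Its degree does not
change, and by \eqref{eq:slope} neither does its slope. So it moves by
$js+O(1)$, and it moves by at least $-jc_-$. Now let $j\to\infty$.
\end{proof}

\subsection{The non-degenerate case}

\begin{Proposition}
\label{prop:nondeg}
Let $\bx$ be a capped one-periodic orbit of $H$ of index $n$, whose
linearized return map is a rotation with all angles in $(0,\pi/4)$.
Assume that $A=\CA(\bx)$ satisfies $A+c_-<N$. Then the finite bars of
all the iterates $H^{(l)}$ have length at most $2(A+c_-)$. Moreover,
$[M]$ is represented in $\HF_n^{<2A+}(H^{(2)})$ by a class with leading
term $\bx^2$.
\end{Proposition}

\begin{proof}
Let $\theta_j$ be the angles. Throughout, $R$ denotes a large integer
such that each $R\theta_j$ is within $\theta_j/2$ of $2\pi\Z$. There
are infinitely many such $R$. The linearizations of $x^{1+R}$ and of
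$x^{1-R}$ are then rotations with angles in $(0,\pi/2)$. Their indices
are $n+2d$ and $n-2d$ for some $d$.

By Lemma \ref{lemma:bars}(a) and \eqref{eq:short}, the generators
$\bx^{1\pm R}$ are the leading terms of classes
$$
w_{\pm R}\in\HF^{(-L,0+)+(1\pm R)A}\big(H^{(1\pm R)}\big),
$$
where $L=L(R)\to\infty$. Call a class $a\in\HF^{<b}(H^{(l)})$
\emph{torsion} if it vanishes in $\HF(H^{(l)})$. Lemma
\ref{lemma:bars}(a) also gives the following.
\begin{itemize}
\item[$(*)$] Fix $l$, $L_0$ and a torsion class
$a\in\HF^{<b}(H^{(l)})$. Then, for large $R$, the product $a\cdot w_R$
vanishes in the window $(b-L_0,b)+(1+R)A$.
\end{itemize}
Indeed, if $a$ vanishes at the level $b'$, then $a\cdot w_R$ vanishes
in the window $(b-L_0,b')+(1+R)A$. By \eqref{eq:short}, the map from
the first window to the second is injective for large $R$.

Put $\xi_R=w_R\cdot w_{-R}$. For a fixed iterate of $H$ and a bounded
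range of degrees, the actions of the generators are bounded. So for
large $R$ we have $\xi_R\in\HF_n^{<2A+}(H^{(2)})$. By
\eqref{eq:localproduct}, its leading term is $\bx^2$.

The class $\xi_R$ is not torsion. Otherwise $(*)$ would give
$\xi_R\cdot w_{R'}=0$ for large $R'$, whereas this product has the
leading term $\bx^{3+R'}\neq0$. Now $\xi_R\cdot e_-^2$ is a non-zero
class of degree $n$ for the zero Hamiltonian, at the level
$2(A+c_-)<2N$. By \eqref{eq:unit}, it equals $[M]$. Hence $\xi_R$
represents $[M]$.

Finally, let $a\in\HF^{<b}(H^{(l)})$ be a homogeneous torsion class.
Take $L_0$ so large that truncation at $b+2A-L_0$ does not affect the
homology of $H^{(l+2)}$ in the degree of $a$. By $(*)$ and
associativity, $a\cdot\xi_R=(a\cdot w_R)\cdot w_{-R}=0$ for large $R$.
Multiplying by $e_-^2$, we see that $a$ vanishes at every level above
$b+2(A+c_-)$. This is the asserted bound on the bars.
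\end{proof}

\subsection{End of the proof}

Choose $H$ generating $\varphi^l$ with $\gamma(H)<\eps_n$. Choose $\bx$
with $\CA(\bx)=c_+$ and $\HF_n(\bx)\neq0$. By Lemma
\ref{lemma:bars}(b),
$$
\Delta(\bx)\leq c_++c_-<\eps_n .
$$
By Theorem \ref{thm:sdm}, $x$ is a non-degenerate fixed point of
$\varphi^l$. By Lemma \ref{lemma:linear}, it satisfies the hypotheses
of Proposition \ref{prop:nondeg}.

\emph{Proof of} (i). The finite bars of all maps $\varphi^{lk}$ have
uniformly bounded length. Bar lengths depend only on the map and are
Lipschitz in Hofer's metric. So the same holds for all $\varphi^k$. By
Lemma \ref{lemma:bars}(a), $\varphi^k$ has no finite bars when $|k|$ is
large. By \eqref{eq:smith}, a finite bar of $\varphi^k$ would give one
for each $\varphi^{2^jk}$. Hence no iterate has a finite bar, and (i)
follows from \eqref{eq:count}.

\emph{Proof of} (ii). Let $\tilde M\to M$ be a connected finite
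covering of degree at least two. The manifold $\tilde M$ is monotone
with the same $N$, and the lift $\tilde H$ of $H$ has finitely many
periodic points. The sum of all lifts of a cycle representing $[M]$
represents $[\tilde M]$, so $c_-(\tilde H)\leq c_-(H)$. Thus
Proposition \ref{prop:nondeg} applies to two different lifts $\bx_1$
and $\bx_2$ of $\bx$. It gives two representatives of $[\tilde M]$ for
$\tilde H^{(2)}$, with leading terms $\bx_1^2$ and $\bx_2^2$. Their
difference is a non-zero torsion class. But the argument for (i) shows
that $\tilde H^{(2)}$ has no finite bars, a contradiction.

\emph{Proof of} (iii). Fix a small $\eps>0$. Choose $R$ as in
Proposition \ref{prop:nondeg}, and also such that all the numbers
$R\alpha_i$ in \eqref{eq:spectrum} are within $\eps$ of $2N\Z$. As
there are no finite bars, we can take $L=\infty$ in the definition of
$w_{\pm R}$. The classes $u_\pm=w_{\pm R}\cdot e_-$ then satisfy
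$u_+u_-=[M]$ and
$$
0\leq c\big(u_+,H^{(R)}\big)+c\big(u_-,H^{(-R)}\big)\leq2\gamma(H)<1 .
$$
This sum is within $2\eps$ of $2N\Z$, so it is at most $2\eps$. Up to
recapping, the homogeneous units of the quantum homology over $\F_2$
form a finite group. Let $m$ be its order. The triangle inequality,
applied to $u_\pm^m$, gives $\gamma(H^{(mR)})\leq2m\eps$. Since $\eps$
is arbitrary and $R$ can be taken arbitrarily large, (iii) follows.
\qed

\end{document}
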